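# Counting Twists: A Weak Law for Word Length along Teichmüller Geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract**

A typical Teichmüller geodesic of length $T$ is tracked by a mapping class whose word length is known to be at least of order $T\log T$. Its asymptotic size has not been determined. There are two obstacles: (i) the Dehn twisting per unit of time has infinite mean, and (ii) the word metric is known only up to multiplicative constants. We prove that word length divided by $T\log T$ converges in probability to a positive constant, for every finite generating set and every ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure. For the Masur–Veech measure, the limit is an explicit combination of area Siegel–Veech constants and stable lengths of Dehn twists.

We apply this result to lattice point counting. All but a vanishing proportion of the mapping classes in a Teichmüller ball of radius $R$ have word length asymptotic to the same constant times $R\log R$.

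## 1 Introduction

Gadre, Maher and Tiozzo (2017) compared the word metric of the mapping class group with the geometry of a Lebesgue-typical Teichmüller ray. They showed that word length grows superlinearly along the ray, which distinguishes Lebesgue measure from hitting measures of random walks. Gadre (2017) proved trimmed strong laws for the excursions of the ray into the thin part of moduli space, and deduced that word length is at least a constant times $T\log T$ at time $T$. These works leave open whether word length has an asymptotic equivalent, and how it would depend on the generators.

In genus one the answer is classical. For the standard generators, word length is essentially a sum of partial quotients. These have tail index one, and Khinchin (1935) proved that the sum of the first $n$ is asymptotic in probability to $n\log n/\log2$. Diamond and Vaaler (1986) gave the trimmed strong law.

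The main difficulty in higher genus is the word metric. The distance formula of Masur and Minsky (2000) has multiplicative errors, so it can yield an order of magnitude but not a limit. Twists about disjoint curves commute, and their lengths need not add. Moreover, word geodesics need not project to quasi-geodesics of the curve graph (Rafi and Verberne, 2021).

In this paper we settle the question in the sense of convergence in probability. If $W_T$ is the word length accumulated by time $T$, then
$$
\frac{W_T}{T\log T}\overset{p}{\to}c_\nu\in(0,\infty), \tag{1.1}
$$
where $\nu$ is any ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure and $c_\nu$ is given by (2.4) below.

The infinite mean is what makes a limit accessible. With tail index one, all dyadic sizes of twist contribute equally. Hence almost all twisting comes from large, rare twists, and everything else costs $o(T\log T)$. The multiplicative errors of the distance formula affect only this remainder. Large twists are separated by definite progress in the curve graph, and we show that this makes their word lengths add. Each of them costs its stable length.

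Section 2 introduces the setting and a weak law for twists. Section 3 states the results on word length, and Section 4 concludes. The proofs are collected in the Appendix.

## 2 Word length and cylinder excursions

Let $S$ be a closed oriented surface of genus $g\ge2$, and let $\Gamma$ be its mapping class group. Fix any finite generating set, with word length $|x|$ and metric $d(x,y)=|x^{-1}y|$. Let $\mathcal T$ be Teichmüller space, with the metric $d_{\mathcal T}$ given by half the logarithm of the dilatation, and fix $o\in\mathcal T$.

The group $\mathrm{SL}_2(\mathbb R)$ acts on the moduli space of unit-area holomorphic quadratic differentials, and $a_t=\operatorname{diag}(e^t,e^{-t})$ is the geodesic flow. Throughout, $\nu$ is an ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure on this space, with expectation $\mathbb E$.

A lift of a differential $q$ determines a unit-speed geodesic $(X_t)$ in $\mathcal T$. Choose $x_t\in\Gamma$ such that $x_to$ is an orbit point nearest to $X_t$, and put
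$$
W_T(q)=d(x_0,x_T). \tag{2.1}
$$
Our estimates do not depend on the lift or on how ties are broken.

For a multicurve $\sigma$ and $z\in\mathbb Z^\sigma$, let $D^z=\prod_{\alpha\in\sigma}D_\alpha^{z_\alpha}$, where $D_\alpha$ is the Dehn twist about $\alpha$. Its stable length is
$$
\|z\|_\sigma=\lim_{k\to\infty}|D^{kz}|/k. \tag{2.2}
$$
This is invariant under conjugation. It extends to a norm on $\mathbb R^\sigma$, because multitwist subgroups are undistorted (Farb, Lubotzky and Minsky, 2001). There are finitely many $\Gamma$-orbits of multicurves, so these norms are uniformly comparable to the $\ell^1$ norm.

### 2.1 Properties of twists and number of excursions

Call $\theta\in\mathbb R/\pi\mathbb Z$ a *cylinder direction* of $q$ if it contains a flat cylinder. The cores of the maximal cylinders $Z$ in this direction form a multicurve $\sigma_\theta$. Define
$$
m_\theta=\|(\operatorname{mod}Z)_Z\|_{\sigma_\theta},\qquad
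n_\theta=\frac{m_\theta}{|\sin\theta\cos\theta|},\qquad
t_\theta=\tfrac12\log|\tan\theta|,
$$
where the modulus of a cylinder is its height divided by its circumference. By rotation invariance, almost every $q$ has no horizontal or vertical saddle connection, so these numbers are finite. Following the same cylinders along the flow gives
$$
m_\theta(a_tq)=\frac{n_\theta}{2\cosh 2(t-t_\theta)}. \tag{2.3}
$$
Thus $t_\theta$ is the time at which the excursion is deepest. We shall see that $n_\theta$ is, up to a bounded error, the stable length of the multitwist performed during the excursion. Put
$$
c_\nu=\frac4\pi\,\mathbb E\,\#\{\theta:m_\theta\ge1\},\qquad
\Sigma_T=\sum_{\theta:\ t_\theta\in[0,T],\ n_\theta\ge1}n_\theta. \tag{2.4}
$$

**Lemma 2.1.** *We have $0<c_\nu<\infty$, and the points $(t_\theta,n_\theta)$ have intensity $c_\nu\,dt\,dn/n^2$. Moreover,*
$$
\frac{\Sigma_T}{T\log T}\overset{p}{\to}c_\nu,\qquad\text{as }T\to\infty.
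$$

**Remark 2.1.** The intensity is an instance of the Siegel–Veech formula (Veech, 1998). The weak law is close to the strong laws of Gadre (2017), which use weights that do not involve the word metric. We include a short proof for our weights.

## 3 Asymptotics for word length

Section 3.1 treats geodesics drawn from an invariant measure. Section 3.2 treats rays from a fixed point and elements of a large ball.

### 3.1 Asymptotics under an invariant measure

**Theorem 3.1.** *For every finite generating set of $\Gamma$ and every ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure $\nu$,*
$$
\frac{W_T}{T\log T}\overset{p}{\to}c_\nu,\qquad\text{as }T\to\infty.
$$

The constant simplifies for the Masur–Veech probability measure on the principal stratum. Say that a curve has type $0$ if it is nonseparating, and type $k$ if it cuts off genus $k$, where $1\le k\le g/2$. Let $\tau_k$ be the stable length of a Dehn twist about a curve of type $k$. Let $\kappa_k$ be the area Siegel–Veech constant of type $k$, normalized by
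$$
\mathbb E\sum_{Z\text{ of type }k}\operatorname{area}(Z)\,\mathbb 1\{\text{circumference of }Z\le L\}=\pi\kappa_kL^2.
$$

**Corollary 3.1.** *For the Masur–Veech measure, the limit in Theorem 3.1 is*
$$
c_*=4\sum_{0\le k\le g/2}\tau_k\kappa_k. \tag{3.1}
$$

**Remark 3.1.** The generating set enters (3.1) only through the stable lengths of $\lfloor g/2\rfloor+1$ twists. As a check on the normalization, the torus has $\kappa_0=3/\pi^2$, so (3.1) would give $12/\pi^2$ when $\tau_0=1$. This agrees with Khinchin's law, since $n$ partial quotients take time asymptotic to $n\pi^2/(12\log 2)$.

### 3.2 Asymptotics for rays and balls

For a measured foliation $\lambda$, write $\|\lambda\|_X$ for the square root of its extremal length on $X$. Let $\gamma_\lambda$ be the ray from $o$ along which $\|\lambda\|$ decays like $e^{-t}$. Choose $y_T(\lambda)\in\Gamma$ such that $y_T(\lambda)o$ is an orbit point nearest to $\gamma_\lambda(T)$.

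Let $\mathbb P_o$ be the normalized Thurston measure on $\{\|\lambda\|_o\le1\}$. It induces the Lebesgue measure class on projective measured foliations.

**Theorem 3.2.** *Let $c_*$ be given by (3.1).*

*(i) Under $\mathbb P_o$, $\ |y_T|/(T\log T)\overset{p}{\to}c_*$ as $T\to\infty$.*

*(ii) Let $\Gamma_R=\{x\in\Gamma:d_{\mathcal T}(o,xo)\le R\}$. For every $\delta>0$,*
$$
\frac1{\#\Gamma_R}\,\#\Big\{x\in\Gamma_R:\Big|\frac{|x|}{R\log R}-c_*\Big|>\delta\Big\}\to0,\qquad\text{as }R\to\infty.
$$

## 4 Conclusions

We have obtained three results. First, word length along Teichmüller geodesics obeys a weak law with normalization $T\log T$ under every ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure. Second, for the Masur–Veech measure the limit is the explicit constant (3.1). Third, the same constant gives the word length of typical elements of Teichmüller balls.

We have not studied fluctuations. By analogy with continued fractions, one expects them to be of order $T$, with a stable limit of index one. A proof would require much finer control of the small twists, which we treat as an error term.

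## Appendix

Constants $C$ may change from line to line. They depend only on $S$, $o$, $\nu$ and the generators, and any further dependence is shown by a subscript.

A point of $\mathcal T$ is *$\varepsilon$-thick* if its hyperbolic systole is at least $\varepsilon$. By Mumford compactness, such a point lies within distance $C_\varepsilon$ of $\Gamma o$. Let $p(\varepsilon)$ be the $\nu$-probability that $X_0$ is not $\varepsilon$-thick, so that $p(\varepsilon)\to0$ as $\varepsilon\to0$. We write
$$
\ell=(\log T)^2,\qquad b=(\log T)^3.
$$

## A Proof of Lemma 2.1 and isolation of large twists

We use two results on invariant measures.

**(D1)** There is $a>0$ such that, for all $\mathrm{SO}(2)$-invariant $f,f'\in L^2(\nu)$,
$$
|\operatorname{Cov}(f,f'\circ a_t)|\le Ce^{-a|t|}\|f\|_2\|f'\|_2.
$$
Indeed, $\nu$ is affine (Eskin and Mirzakhani, 2018), so it has a spectral gap (Avila and Gouëzel, 2013). This gives the stated decay (Ratner, 1987).

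**(D2)** The probability that $q$ has two non-parallel saddle connections of length at most $r$ is $o(r^2)$ as $r\to0$. This is the theorem of Avila, Matheus and Yoccoz (2013), applied to the orientation double cover when $q$ is not a square.

### A.1 Proof of Lemma 2.1

Two cylinders of modulus greater than one have disjoint cores, since the square of an intersection number is at most the product of the extremal lengths. Hence there is a constant $m_0$ such that
$$
\#\{\theta:m_\theta>m_0\}\le3g-3\quad\text{for every }q. \tag{A.1}
$$

Let $\pm w_\theta$ be the vectors in direction $\theta$ with $|w_\theta|^2=1/m_\theta$. An element $A\in\mathrm{SL}_2(\mathbb R)$ preserves areas. It therefore multiplies all moduli in direction $\theta$ by $|w_\theta|^2/|Aw_\theta|^2$, and it maps $\pm w_\theta(q)$ to the corresponding vectors of $Aq$. This also proves (2.3).

The measure $\frac12\mathbb E\sum_\theta(\delta_{w_\theta}+\delta_{-w_\theta})$ on $\mathbb R^2\setminus\{0\}$ is thus invariant. It is finite near the origin by (A.1), hence locally finite, and so it is a multiple of Lebesgue measure. The multiple is positive because every $q$ has a cylinder (Masur, 1986). By (2.4) it equals $c_\nu/4$. In particular,
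$$
\mathbb E\,\#\{\theta:m_\theta\ge m\}=\frac{\pi c_\nu}{4m}. \tag{A.2}
$$
In each of the four quadrants, $w=n^{-1/2}(\pm e^{-t},\pm e^t)$ and $dw=dt\,dn/n^2$. This gives the asserted intensity.

By this intensity, the probability that $\Sigma_T$ contains a term larger than $T\sqrt{\log T}$ tends to zero. The terms in $[1,b]\cup[T,T\sqrt{\log T}]$ have expected sum $O(T\log\log T)$. Thus
$$
\Sigma_T=\Sigma'_T+o_p(T\log T), \tag{A.3}
$$
where $\Sigma'_T$ is the sum over $J=\{\theta:t_\theta\in[0,T],\ b\le n_\theta\le T\}$.

Define the rotation-invariant function $F$ and its integral $I_T$ by
$$
F=\frac4\pi\sum_\theta m_\theta\mathbb 1\{b\le m_\theta\le T\},\qquad I_T=\int_0^TF(a_tq)\,dt.
$$
By (A.2), $\mathbb EI_T=c_\nu T\log(T/b)=\mathbb E\Sigma_T'$. By (A.1) and (A.2), $\mathbb EF^2\le CT$. Hence (D1) gives $\operatorname{Var}I_T\le CT^2$, and $I_T/(T\log T)\overset p\to c_\nu$.

Write $I_T=\sum_\theta\zeta_\theta$, where $\zeta_\theta$ is the contribution of direction $\theta$. The integral of (2.3) over $\mathbb R$ is $\pi n_\theta/4$, so $0\le\zeta_\theta\le n_\theta$. For fixed $R$, we have $\zeta_\theta\ge(1-Ce^{-2R})n_\theta$ whenever $t_\theta\in[R,T-R]$ and $2e^{2R}b\le n_\theta\le T$. The rest of $J$ has expected total twist at most $C_RT$.

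Since $I_T$ and $\Sigma'_T$ have equal means,
$$
\mathbb E|I_T-\Sigma'_T|\le2\,\mathbb E\sum_{\theta\in J}(n_\theta-\zeta_\theta)\le Ce^{-2R}T\log T+C_RT.
$$
Divide by $T\log T$, and let $T\to\infty$ and then $R\to\infty$. Together with (A.3), this proves the lemma. $\square$

### A.2 Isolation of large twists

Fix $\varepsilon>0$. Call $\theta$ *isolated* if $t_\theta\in[0,T-2\ell]$, $b\le n_\theta\le T$, and the following hold:

(a) no other direction $\theta'$ has $n_{\theta'}\ge n_\theta$ and $|t_{\theta'}-t_\theta|\le3\ell$;

(b) $X_t$ is $\varepsilon$-thick for at least half of the interval $[t_\theta+\ell,t_\theta+2\ell]$.

Let $\Delta_T$ be the part of $\Sigma_T$ coming from directions that are not isolated.

**Lemma A.1.** *For every $\delta>0$,*
$$
\limsup_{T\to\infty}\nu(\Delta_T>\delta T\log T)\le Cp(\varepsilon)/\delta.
$$

*Proof.* By (A.3), it suffices to consider $\theta\in J$. Those with $t_\theta>T-2\ell$ have expected total twist $O(\ell\log T)$. We count the others according to $t_\theta\in[j,j+1)$ and $n_\theta\in[m,2m)$, where $j$ is an integer and $m\in[b/2,T]$ is a power of two. By stationarity we may take $j=0$.

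Let $\psi$ be the indicator that some direction has $m_\theta\ge m/8$. It is rotation invariant, and $\mathbb E\psi\le C/m$. By (2.3) and (A.1), for each integer $i$ at most $(3g-3)\psi(a_iq)$ directions have $t_\theta\in[i,i+1)$ and $n_\theta\ge m$.

Let $\chi$ be the indicator that $X_0$ is not $\varepsilon$-thick, which is also rotation invariant. By (D1), the expected number of directions in our class that fail (b) is at most
$$
\frac C\ell\int_\ell^{2\ell+1}\mathbb E[\psi\cdot\chi\circ a_t]\,dt
\le C\Big(\frac{p(\varepsilon)}m+e^{-a\ell}\Big)=\frac{Cp(\varepsilon)+o(1)}m.
$$

For (a), fix $R\ge2$. If $|t_{\theta'}-t_\theta|\le R$, then (2.3) shows that both directions contain cylinders of modulus at least $m/C_R$ on $q$. These have circumference at most $C_Rm^{-1/2}$, and their boundaries contain non-parallel saddle connections. By (D2), this has probability $o(1/m)$.

By (D1), the remaining failures of (a) have expected number at most
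$$
C\sum_{R-1\le|i|\le3\ell+2}\mathbb E[\psi\cdot\psi\circ a_i]\le C\Big(\frac\ell{m^2}+\frac{e^{-aR}}m\Big).
$$

Since $m\ge b/2$ and $\ell/b\to0$, all the $o(\cdot)$ terms are uniform in $m$. Multiply by $2m$ and sum over the $O(T\log T)$ pairs $(j,m)$. The expected contribution to $\Delta_T$ is at most
$$
C\big(p(\varepsilon)+e^{-aR}+o(1)\big)T\log T.
$$
Apply Markov's inequality and let $R\to\infty$. $\square$

## B Proofs of Theorems 3.1 and 3.2

### B.1 Results on subsurface projections

Fix a complete marking of $S$, and identify $x\in\Gamma$ with the image of this marking under $x$. Let $Y$ range over isotopy classes of essential connected subsurfaces other than pairs of pants, including annuli and $S$. Write $\mathcal C(Y)$ for the curve graph, $d_Y$ for the diameter of the union of the projections to it, and $[u]_M=u\mathbb 1\{u\ge M\}$. A multicurve *cuts* $Y$ if its projection to $Y$ is nonempty.

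For the annulus about $\alpha$ there is an integer-valued signed twist $\operatorname{tw}_\alpha$. Up to bounded errors, it is additive, its absolute value is $d_\alpha$, and $\operatorname{tw}_\alpha(x,D^zx)=z_\alpha$ for every multitwist about a multicurve containing $\alpha$ (Masur and Minsky, 2000).

We use the following results, where $M_0$ is a sufficiently large constant.

**(G1)** For each $M\ge M_0$, $d(x,y)$ and $\sum_Y[d_Y(x,y)]_M$ agree up to multiplicative and additive constants depending on $M$ (Masur and Minsky, 2000).

**(G2)** The graph $\mathcal C(S)$ is hyperbolic, and the systoles along a Teichmüller geodesic form a uniform unparametrized quasi-geodesic in it (Masur and Minsky, 1999).

**(G3)** If $Y'$ is a proper subsurface of $Y$ and $d_{Y'}(x,y)>M_0$, then every geodesic of $\mathcal C(Y)$ between the projections of $x$ and $y$ passes within $M_0$ of $\partial Y'$ (Masur and Minsky, 2000). If $Y$ and $Y'$ overlap, then $\min\{d_Y(x,\partial Y'),d_{Y'}(x,\partial Y)\}\le M_0$ (Behrstock, 2006).

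**(G4)** Given $x$ and a multicurve $\sigma$, there is $x^\sigma\in\Gamma$ such that $(x^\sigma)^{-1}\sigma$ belongs to a fixed finite set, and $d_Y(x,x^\sigma)\le C$ whenever $\sigma$ does not cut $Y$. This is the projection to the product region of $\sigma$ (Behrstock and Minsky, 2008). It follows that $d_Y(x^\sigma,\sigma)\le C$ whenever $\sigma$ cuts $Y$.

From now on, fix $M=3M_0$.

**(G5)** The distance formula of Rafi (2007), applied to the orbit of $o$, gives
$$
\sum_{Y\text{ not an annulus}}[d_Y(x,y)]_M+\#\{\alpha:d_\alpha(x,y)\ge M\}\le C\big(d_{\mathcal T}(xo,yo)+1\big).
$$

**(G6)** Suppose that $q$ has no horizontal or vertical saddle connection, that $r<s$, and that $X_r,X_s$ are $\varepsilon$-thick. If $\alpha$ is the core of a maximal cylinder $Z$ in direction $\theta$, put $n_Z=\operatorname{mod}Z/|\sin\theta\cos\theta|$. Then
$$
\big|\operatorname{tw}_\alpha(x_r,x_s)\mp n_Z\mathbb 1\{t_\theta\in[r,s]\}\big|\le B_\varepsilon,
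$$
with a sign depending only on $\theta$. If $\alpha$ is not the core of a cylinder, then $|\operatorname{tw}_\alpha(x_r,x_s)|\le B_\varepsilon$. Here $B_\varepsilon$ is a constant.

Statement (G6) combines two twisting estimates of Rafi (2007, 2014) and Choi, Rafi and Series (2008). We recall them because the additive form of the error matters.

First, at a thick time the marking has bounded twist about $\alpha$ relative to one of the two foliations of $q$. Which foliation it is changes at the balance time of $\alpha$, and for a cylinder core this time is $t_\theta$.

Second, consider a horizontal and a vertical leaf crossing the annular cover of $\alpha$. Outside the flat cylinder, or off the geodesic representative if there is no cylinder, they meet a bounded number of times by Gauss–Bonnet. Inside a cylinder of height $H$ and circumference $L$, they meet $H|\tan\theta+\cot\theta|/L+O(1)=n_Z+O(1)$ times.

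**(G7)** If a Teichmüller segment of length $L\ge C_\varepsilon$ is $\varepsilon$-thick for at least half of its length, then the systoles at its endpoints are at distance at least $L/C_\varepsilon$ in $\mathcal C(S)$ (Dowdall, Duchin and Masur, 2014).

Applying (G1) with a larger threshold gives the following rule. For nonnegative numbers $e_Y,e'_Y$,
$$
d_Y(x,y)\le e_Y+e_Y'+C\ \text{ for all }Y
\quad\Longrightarrow\quad
d(x,y)\le C'\Big(1+\sum_Y\big([e_Y]_M+[e_Y']_M\big)\Big). \tag{B.1}
$$

### B.2 Two estimates for the word metric

The first estimate computes the cost of one large multitwist, with no multiplicative loss in the main term.

**Lemma B.1.** *Let $\sigma$ be a multicurve with $d_\alpha(x,y)\ge M$ for all $\alpha\in\sigma$, and put $z_\alpha=\operatorname{tw}_\alpha(x,y)$. Let $E$ be the sum of $[d_Y(x,y)]_M$ over all $Y$ except the annuli about the curves of $\sigma$. For every $\beta>0$,*
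$$
\big|d(x,y)-\|z\|_\sigma\big|\le\beta\|z\|_\sigma+CE+C_\beta.
$$

*Proof.* We first show that
$$
d_Y(x,\sigma)\le d_Y(x,y)+C\quad\text{whenever }\sigma\text{ cuts }Y. \tag{B.2}
$$
Choose $\alpha\in\sigma$ that cuts $Y$. If $\alpha$ lies in $Y$, then (B.2) follows from the first part of (G3). Otherwise $Y$ overlaps the annulus about $\alpha$. If both $d_Y(x,\alpha)$ and $d_Y(y,\alpha)$ exceeded $M_0$, the second part of (G3) would give $d_\alpha(x,y)\le2M_0<M$. So one of them is at most $M_0$, and (B.2) follows. The same bound holds for $d_Y(y,\sigma)$.

Let $u=x^\sigma$ and $v=y^\sigma$. By (G4), (B.2) and (B.1),
$$
d(x,u)+d(y,v)\le C(E+1).
$$

Next compare $D^zu$ with $v$.

- If $\sigma$ cuts $Y$, both project within a bounded distance of $\sigma$, since $D^z$ fixes $\sigma$.
- If $Y$ is the annulus about a curve of $\sigma$, their projections are a bounded distance apart by the choice of $z$.
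- For all other $Y$, the multitwist moves projections by a bounded amount, so $d_Y(D^zu,v)\le d_Y(x,y)+C$.

Thus (B.1) gives $d(D^zu,v)\le C(E+1)$.

Finally, $d(u,D^zu)$ is the word length of the multitwist with exponents $z$ about $u^{-1}\sigma$, and this multicurve belongs to a fixed finite set. For each multicurve in that set,
$$
\|z\|\le|D^z|\le(1+\beta)\|z\|+C_\beta.
$$
The lower bound is subadditivity. For the upper bound, choose finitely many integer vectors $e$ whose directions are sufficiently dense. Replace them by multiples so that $|D^e|\le(1+\beta/2)\|e\|$. Then write $z$ as an integer multiple of one of them, plus a remainder of norm at most $\beta\|z\|/C+C_\beta$, with $C$ large. The triangle inequality completes the proof. $\square$

The second estimate gives additivity. It rests on the weak contraction property of Behrstock (2006) and Duchin and Rafi (2009). Exponential estimates of this kind are also used by I. Choi (2024).

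**Lemma B.2.** *Let $u,v\in\Gamma$, and parametrize a geodesic from $u$ to $v$ in $\mathcal C(S)$ by arc length. Let $\rho(x)$ be the parameter of a point on it nearest to $x$. There is a constant $C$ such that, if*
$$
\rho(y)-\rho(x)\ge C\log(d(x,y)+2),
$$
*then*
$$
d(x,y)\ge d(x,u)+d(u,y)-C\big(d(u,v)+1\big).
$$

*Proof.* We claim that there are constants $K,C_1$ such that
$$
\rho(y')-\rho(x')\ge K\quad\Longrightarrow\quad
\max\{d(x',u),d(y',u)\}\le C_1\big(d(x',y')+d(u,v)+1\big). \tag{B.3}
$$

By hyperbolicity, a geodesic $[x',u]$ in $\mathcal C(S)$ projects to parameters at most $\rho(x')+C$. Likewise $[y',v]$ projects to parameters at least $\rho(y')-C$. For large $K$, no boundary $\partial Y$ can lie within $M_0$ of both geodesics. By (G3), every proper $Y$ then has $d_Y(x',u)\le M_0$ or $d_Y(y',v)\le M_0$. In either case,
$$
d_Y(x',u)\le d_Y(x',y')+d_Y(u,v)+C.
$$
This also holds for $Y=S$, because $[x',y']$ passes within a bounded distance of the projection of $x'$. Now (B.1) and (G1) bound $d(x',u)$. The symmetric argument bounds $d(y',v)$, and (B.3) follows.

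Let $x=g_0,\dots,g_N=y$ be a word geodesic. The increments of $\rho(g_i)$ are bounded. Taking first passages over equally spaced levels, we find indices $i_1<\dots<i_{2k}$ along which $\rho$ increases by at least $K$ at each step, with
$$
k\ge(\rho(y)-\rho(x))/C-1.
$$

Suppose that $d(g_i,u)>2C_1(d(u,v)+1)$ for all $i$. Then (B.3) gives
$$
\max\{d(g_{i_j},u),d(g_{i_{j+1}},u)\}\le2C_1(i_{j+1}-i_j).
$$
Put $L_j=i_{k+j}-i_{k+1-j}$. Since the path is a geodesic, for $1\le j<k$ we have
$$
L_j\le d(g_{i_{k+j}},u)+d(g_{i_{k+1-j}},u)\le2C_1(L_{j+1}-L_j).
$$
As $L_1\ge1$, this yields $N\ge(1+1/(2C_1))^{k-1}$. That contradicts the hypothesis if its constant is large enough.

Hence some $g_i$ lies within $2C_1(d(u,v)+1)$ of $u$. The conclusion follows from $d(x,y)=d(x,g_i)+d(g_i,y)$. $\square$

### B.3 Proof of Theorem 3.1

Fix $\varepsilon,\beta\in(0,1)$. Suppose that $q$ has no horizontal or vertical saddle connection, that $X_0$ and $X_T$ are $\varepsilon$-thick, and that $\Sigma_T\le T^2$. We show that, for all sufficiently large $T$,
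$$
|W_T-\Sigma_T|\le\beta\Sigma_T+C\Delta_T+C_{\varepsilon,\beta}T. \tag{B.4}
$$
The constant multiplying $\Delta_T$ does not depend on $\varepsilon$ or $\beta$.

*Single segments.* For $\varepsilon$-thick times $r<s$ in $[0,T]$, let $\Delta[r,s]$ be the part of $\Delta_T$ with $t_\theta\in[r,s]$. We have $d_{\mathcal T}(x_ro,x_so)\le s-r+C_\varepsilon$. So by (G5), the non-annular terms in (G1) sum to at most $C_\varepsilon(s-r+1)$, and the same bound holds for the number of nonzero annular terms.

By (G6), each annular term is at most $n_Z\mathbb 1\{t_\theta\in[r,s]\}+C_\varepsilon$, where $n_Z=0$ if there is no cylinder. The sum of $n_Z$ over the cylinders in direction $\theta$ is at most $Cn_\theta$. Therefore, if $[r,s]$ contains no isolated $t_\theta$,
$$
d(x_r,x_s)\le C\Delta[r,s]+C_\varepsilon(s-r+1). \tag{B.5}
$$
Counting all directions in the same way gives $d(x_r,x_s)\le C\Sigma_T+C_\varepsilon T\le T^3$ for every such pair $r,s$.

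Suppose instead that $[r,s]$ contains exactly one isolated $t_\theta$. Let $\sigma$ consist of the curves of $\sigma_\theta$ with $d_\alpha(x_r,x_s)\ge M$. By (G6), the twists about the curves of $\sigma_\theta$ equal $n_Z$ up to errors $C_\varepsilon$ and a common sign. The curves omitted from $\sigma$ have $n_Z\le C_\varepsilon$. Since $n_\theta=\|(n_Z)_Z\|_{\sigma_\theta}$, the vector $z$ of Lemma B.1 satisfies $|\|z\|_\sigma-n_\theta|\le C_\varepsilon$. Bounding $E$ as in (B.5), we obtain
$$
|d(x_r,x_s)-n_\theta|\le\beta n_\theta+C\Delta[r,s]+C_{\varepsilon,\beta}(s-r+1). \tag{B.6}
$$

*Cutting the geodesic.* List the isolated directions as $\theta_1,\dots,\theta_N$, with times $t_1<\dots<t_N$. By condition (a), consecutive times are more than $3\ell$ apart, so $N\le T$. Let $r_j$ and $s_j$ be the first and last $\varepsilon$-thick times in $[t_j+\ell,t_j+2\ell]$. Put $r_0=0$ and $r_{N+1}=T$.

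For $1\le j\le N$, the interval $[r_{j-1},r_j]$ contains exactly one isolated time. The interval $[r_N,T]$ contains none. Since $\sum_jn_{\theta_j}=\Sigma_T-\Delta_T$, summing (B.5) and (B.6) gives
$$
\Big|\sum_{j=1}^{N+1}d(x_{r_{j-1}},x_{r_j})-\Sigma_T\Big|\le\beta\Sigma_T+C\Delta_T+C_{\varepsilon,\beta}T. \tag{B.7}
$$
By the triangle inequality, $W_T$ is at most the sum on the left.

*Additivity.* Fix $1\le j\le N$, and take $u=x_{r_j}$ and $v=x_{s_j}$ in Lemma B.2. By condition (b), the segment $[r_j,s_j]$ has length at least $\ell/2$ and is thick for at least half of its length. Thus (G7) gives $d_S(u,v)\ge\ell/C_\varepsilon$.

By (G2), $x_{r_{j-1}}$ projects within $C_\varepsilon$ of the initial point of $[u,v]$, and $x_T$ projects within $C_\varepsilon$ of its final point. Since $\ell=(\log T)^2$ and $d(x_{r_{j-1}},x_T)\le T^3$, the hypothesis of Lemma B.2 holds for large $T$. Hence
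$$
d(x_{r_{j-1}},x_T)\ge d(x_{r_{j-1}},x_{r_j})+d(x_{r_j},x_T)-C\big(d(x_{r_j},x_{s_j})+1\big).
$$
The intervals $[r_j,s_j]$ are disjoint and contain no isolated time. Summing over $j$ and using (B.5),
$$
W_T\ge\sum_{j=1}^{N+1}d(x_{r_{j-1}},x_{r_j})-C\Delta_T-C_\varepsilon T.
$$
Together with (B.7), this proves (B.4).

*Conclusion.* By invariance of $\nu$ and Lemma 2.1, the assumptions of (B.4) hold with probability at least $1-2p(\varepsilon)-o(1)$. Given $\delta>0$, choose $\beta$ with $\beta c_\nu<\delta/4$. Lemmas 2.1 and A.1 then give
$$
\limsup_{T\to\infty}\nu\Big(\Big|\frac{W_T}{T\log T}-c_\nu\Big|>\delta\Big)\le2p(\varepsilon)+\frac{Cp(\varepsilon)}\delta.
$$
Let $\varepsilon\to0$. $\square$

### B.4 Proof of Corollary 3.1

We first check that almost every differential in the principal stratum has no two parallel maximal cylinders. This is contained in the description of configurations by Masur and Zorich (2008), and it can be seen directly as follows.

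Local coordinates on the stratum are the periods of the anti-invariant absolute homology of the orientation double cover. A cylinder core $\alpha$ defines a nonzero integral anti-invariant class $\hat\alpha$. Suppose that cylinders with cores $\alpha_1,\alpha_2$ are parallel on a set of positive measure. Parallelism is a real quadratic equation in the periods, so it then holds identically. This forces $\hat\alpha_1=r\hat\alpha_2$ for some nonzero rational $r$.

Shearing a cylinder by $s$ full turns changes the period class by a fixed multiple of $s\operatorname{hol}(\hat\alpha)\operatorname{PD}(\hat\alpha)$, where $\operatorname{hol}$ is the period and $\operatorname{PD}$ is the Poincaré dual. Shearing the two cylinders by $s$ and $-r^2s$ therefore leaves all periods unchanged. This path of marked differentials must be constant. For a suitable integer $s$, however, its endpoint is the image of its starting point under a nontrivial multitwist. Such a multitwist has infinite order and fixes no point of $\mathcal T$, which is a contradiction.

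Thus $m_\theta=\tau_k\operatorname{mod}Z$, where $Z$ is the unique cylinder in direction $\theta$ and $k$ is its type. By the invariance argument of Section A.1, the holonomy vector $v$ and area $A$ of the cylinders of type $k$ have intensity $dv\,\varrho_k(dA)$ for some measure $\varrho_k$. By definition, $\kappa_k=\int A\,\varrho_k(dA)$. Since $\operatorname{mod}Z=A/|v|^2$,
$$
\mathbb E\,\#\{\theta:m_\theta\ge1\}=\sum_k\int\pi\tau_kA\,\varrho_k(dA)=\pi\sum_k\tau_k\kappa_k.
$$
Substituting in (2.4) gives (3.1). $\square$

### B.5 Proof of Theorem 3.2

*Part (i).* Lift the Masur–Veech measure to the unit-area differentials over $\mathcal T$. Its image under the projective class $[\lambda(q)]$ of the contracted foliation has the same null sets as Lebesgue measure, and almost every foliation is arational and uniquely ergodic (Masur, 1982).

We can therefore choose a probability measure $\nu'$, absolutely continuous with respect to the lift, under which $[\lambda(q)]$ has the same law as under $\mathbb P_o$. By absolute continuity, Theorem 3.1 holds under $\nu'$. For the same reason, the $\nu'$-probability that $X_T$ is not $\varepsilon$-thick tends to zero with $\varepsilon$, uniformly in $T$.

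Rays with the same arational, uniquely ergodic foliation stay a bounded distance apart (Masur, 1980). Thus $\sup_{t\ge0}d_{\mathcal T}(X_t,\gamma_{\lambda(q)}(t))<\infty$ almost surely. Since $\Gamma$ acts properly, the variables $d(x_T,y_T)$ are tight. The variable $|x_0|$ is finite and does not depend on $T$. Hence $|y_T|-W_T$ is tight, and (i) follows.

*Part (ii).* We use a shadow argument with the Thurston measure $\mu$, which is $\Gamma$-invariant and homogeneous of degree $h=6g-6$. Write $i(\cdot,\cdot)$ for the intersection number. We also use the standard inequalities
$$
i(\lambda,\xi)\le\|\lambda\|_X\|\xi\|_X,\qquad
\|\lambda\|_X\le e^{d_{\mathcal T}(X,X')}\|\lambda\|_{X'}.
$$

Fix a compact set $\Lambda$ of arational foliations with $\mu(\Lambda)>0$ and $0<\|\lambda\|_o\le1$ on $\Lambda$. For each $\xi\ne0$, we have $i(\lambda,\xi)>0$ for almost every $\lambda$. By compactness, there is $\eta>0$ such that
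$$
\Lambda_\xi=\{\lambda\in\Lambda:i(\lambda,\xi)>\eta\}
$$
has measure at least $\eta$ whenever $\|\xi\|_o=1$.

Take $x\in\Gamma$ with $R_x=d_{\mathcal T}(o,xo)$ large, and put $X=x^{-1}o$. Choose $\xi$ with $\|\xi\|_o=1$ and $\|\xi\|_X=e^{-R_x}$. For $\lambda\in\Lambda_\xi$, define $s$ by $e^s=\|\lambda\|_X$. The two inequalities above give
$$
R_x+\log\eta\le s\le R_x.
$$

Follow the ray from $X$ that contracts $\lambda$ for time $s$. At its endpoint $X'$, the unit-area differential has foliations $\lambda$ and $\lambda'$, where $i(\lambda,\lambda')=1$ and $\|\lambda'\|_X=e^{-s}$. Hence $\|\lambda'\|_o\le1/\eta$.

The pairs with $\lambda\in\Lambda$, $\|\lambda'\|_o\le1/\eta$ and $i(\lambda,\lambda')=1$ form a compact set. They all fill $S$, because $\lambda$ is arational. Filling pairs parametrize quadratic differentials homeomorphically (Gardiner and Masur, 1991), so $d_{\mathcal T}(X',o)\le C$.

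Now apply $x$. If $R_x\in(R-1,R]$, the set $U_x=x\Lambda_\xi$ has measure at least $\eta$, and every $\lambda\in U_x$ satisfies
$$
\|\lambda\|_o\le e^R,\qquad d_{\mathcal T}(\gamma_\lambda(R),xo)\le C.
$$
By properness, these sets have bounded overlap, and $\big||y_R(\lambda)|-|x|\big|\le C$ on $U_x$.

The ray $\gamma_\lambda$ depends only on the projective class of $\lambda$. Homogeneity of $\mu$ and part (i) therefore give
$$
\#\Big\{x:R_x\in(R-1,R],\ \Big|\frac{|x|}{R\log R}-c_*\Big|>\frac\delta2\Big\}
\le Ce^{hR}\,\mathbb P_o\Big(\Big|\frac{|y_R|}{R\log R}-c_*\Big|>\frac\delta4\Big)=o(e^{hR}).
$$

By Athreya, Bufetov, Eskin and Mirzakhani (2012), $\#\Gamma_R$ is asymptotic to a positive multiple of $e^{hR}$. The elements with $R_x\le R-\sqrt R$ are therefore negligible. Sum the last estimate over the remaining unit shells. Their radii $R'$ satisfy $R'\log R'\sim R\log R$ uniformly, and (ii) follows. $\square$
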